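\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\MLS}{MLS}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Magnetic Rigidity of Locally Symmetric Spaces]{Magnetic Marked Length Spectrum Rigidity of Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g_0)$ be a closed, negatively curved, locally symmetric manifold of dimension at least three, and let $(g,\sigma)$ be any Anosov magnetic system on $M$ with the marked length spectrum of $g_0$. We show that $\sigma=0$ and $g$ is isometric to $g_0$, unless $g_0$ is complex hyperbolic and $\Vol(g)<\Vol(g_0)$. The exception is realized by the K\"ahler magnetic systems, and we show that, in an explicit range of field strengths, these are determined up to the sign of the field by their marked length spectrum and volume. This extends the theorem of Hamenst\"adt and Besson--Courtois--Gallot to magnetic flows. A main step is that a continuous conjugacy from any Hamiltonian Anosov flow to the geodesic flow of $g_0$ is smooth.
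\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection*{Motivation and Main Results}
A \emph{magnetic system} on a closed connected $n$-manifold $M$ consists of a Riemannian metric $g$ and a closed $2$-form $\sigma$. Its \emph{magnetic flow} is the flow on the unit tangent bundle $S_gM$ given by
\[
g\Big(\frac{D\dot\gamma}{dt},\,\cdot\,\Big)=\sigma(\dot\gamma,\,\cdot\,).
\]
When this flow is Anosov, each non-trivial free homotopy class carries exactly one closed orbit, and the lengths of these orbits form the \emph{marked length spectrum} $\MLS(g,\sigma)$. All metrics, forms and flows are $C^\infty$, and conjugacies preserve time. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(M,g_0)$ be a closed, negatively curved, locally symmetric manifold of dimension $n\geq3$, and let $(g,\sigma)$ be an Anosov magnetic system on $M$ with $\MLS(g,\sigma)=\MLS(g_0,0)$. If $g_0$ is complex hyperbolic, assume also that $\Vol(g)=\Vol(g_0)$ or that $\sigma$ is exact. Then $\sigma=0$, and there is a diffeomorphism $f:M\to M$ homotopic to the identity with $f^*g_0=g$.
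\end{thm}

The extra assumption in the complex hyperbolic case is needed. Normalize $g_0$ to have curvature in $[-4,-1]$, let $\Omega$ be its K\"ahler form, and put
\begin{equation}\label{eqn:family}
g_\phi\coloneqq\cos^2\phi\;g_0,\qquad \sigma_\phi\coloneqq\sin2\phi\;\Omega,\qquad |\phi|<\pi/2 .
\end{equation}
All of these systems have the marked length spectrum of $g_0$ \cite{Ada}. Our second result shows that they account for the exception.

\begin{thm}\label{thm:kahler}
Let $(M,g_0)$ be a closed complex hyperbolic manifold of real dimension $n\geq4$, normalized as above. Let $(g,\sigma)$ be an Anosov magnetic system on $M$ with $\MLS(g,\sigma)=\MLS(g_0,0)$ and $\sigma$ not exact. Then $\Omega$ is globally defined, and there is a unique $\phi$ with $0<|\phi|<\pi/2$ such that
\[
\Vol(g)=\Vol(g_\phi)\qquad\text{and}\qquad[\sigma]=[\sigma_\phi].
\]
If $\cos2\phi\geq2/n$, then there is a diffeomorphism $f:M\to M$ homotopic to the identity with $f^*g_\phi=g$ and $f^*\sigma_\phi=\sigma$.
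\end{thm}

\begin{rem}
Neither theorem assumes a curvature bound or that $(g,\sigma)$ is close to the model. The condition $\cos2\phi\geq2/n$ holds in every dimension when $|\phi|\leq\pi/6$. For larger $|\phi|$ outside this range, we prove that the flows of $(g,\sigma)$ and $(g_\phi,\sigma_\phi)$ are smoothly and symplectically conjugate, but we do not know whether $g$ must be isometric to $g_\phi$.
\end{rem}

These theorems concern the magnetic form of the Burns--Katok conjecture \cite{BK}. On surfaces, Grognet \cite{Gro} compared negatively curved magnetic flows with geodesic flows, and Marshall Reber \cite{MR} proved deformative rigidity and asked for a global statement. Assenza, de Simoi, Marshall Reber and Terek \cite{AdSMRT} then showed that the marked length spectrum, the area and the class $[\sigma]$ determine an Anosov magnetic surface. They posed the following problem in all dimensions.

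\begin{question}[\cite{AdSMRT}]
If two Anosov magnetic systems have the same marked length spectrum, the same volume and cohomologous magnetic forms, must their metrics be isometric?
\end{question}

Theorems \ref{thm:main} and \ref{thm:kahler} give a positive answer when one system is a locally symmetric geodesic flow, or is $(g_\phi,\sigma_\phi)$ with $\cos2\phi\geq2/n$. The general question contains the Burns--Katok conjecture, and we do not settle it. For $\sigma=0$ and $g$ negatively curved, Theorem \ref{thm:main} is due to Hamenst\"adt \cite{Ham} and Besson, Courtois and Gallot \cite{BCG}. The magnetic results that we know of in higher dimensions are local or conformal. It is observed in \cite{AdSMRT} that a non-positively curved Anosov metric is rigid among magnetic systems whose metric is nearby and has the same volume. Beaufort, Mu\~noz-Thon and Richardson \cite{BMR} proved local and conformal rigidity for the marked \emph{action} spectrum of exact systems.

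Lengths are harder to use than actions. Magnetic geodesics do not minimize length, and a magnetic flow need not preserve a contact form. We deal with this through a dynamical result. Call a flow \emph{Hamiltonian} if its generator spans the kernel of a closed $2$-form $\omega$.

\begin{thm}\label{thm:smooth}
Let $(M,g_0)$ be as in Theorem \ref{thm:main}, let $\psi^t$ be an Anosov flow on a closed manifold $N$, and let $h:N\to S_{g_0}M$ be a homeomorphism conjugating $\psi^t$ to the geodesic flow.
\begin{enumerate}[(i)]
\item The map $h$ is uniformly $C^\infty$ along at least one of the two strong foliations.
\item If $\psi^t$ is Hamiltonian, then $h$ is a $C^\infty$ diffeomorphism, and the lift of $h_*\omega$ is invariant under the identity component of the isometry group of $(\tM,g_0)$.
\end{enumerate}
\end{thm}

\begin{rem}
Part (ii) fails for general Anosov flows. Add to the geodesic vector field a small field tangent to the strong stable foliation. The new flow permutes the strong stable leaves exactly as the old one did, so it has the same periods and is conjugate to it. Its stable multipliers can nevertheless be different.
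\end{rem}

Smoothness of conjugacies is known for three-dimensional contact Anosov flows \cite{FO}, for three-dimensional volume preserving Anosov flows other than constant roof suspensions \cite{GRH2}, and for pairs of bunched contact Anosov flows \cite{GRH1}. In Theorem \ref{thm:smooth}, the flow $\psi^t$ is not assumed to be contact or bunched.

The proof has three steps. First, we expand the temporal distance near one periodic orbit to find coordinates of $h$ that are smooth on one leaf, and we spread this smoothness to all leaves. Expansions of this kind were used in dimension three in \cite{GRH2,GLRH}. Second, we treat the other foliation by viewing symplectic area as a cross ratio, an idea that we take from \cite{Ham}. Third, we construct a magnetic version of the barycenter map of \cite{BCG}, using visual measures based at the image point as Burago and Ivanov do in \cite{BI}.

\subsection*{Organization}
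\begin{itemize}
\item Section \ref{sec:prelim} collects the facts we need about locally symmetric spaces, magnetic flows and the family \eqref{eqn:family}.
\item Section \ref{sec:outline} states the main lemmas and deduces the theorems from them.
\item Sections \ref{sec:smooth} and \ref{sec:kahler} prove the lemmas.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection*{Geometry of $S_{g_0}M$}
Let $G$ be the identity component of the isometry group of $(\tM,g_0)$, and let $\Gamma=\pi_1(M)$. We assume $\Gamma\subset G$. This holds on a finite cover, and we return to $M$ in Section \ref{sec:outline}. The geodesic flow $\psi_0^t$ is right multiplication by a one-parameter group $A=\{a_t\}$ on $S_{g_0}M=\Gamma\backslash G/L$, where $L$ is compact and centralizes $A$.

The strong unstable and stable leaves are the projections of the orbits of nilpotent groups $U^+$ and $U^-$. Their Lie algebras are $\fv^\pm\oplus\fz^\pm$, where $\fz^\pm=[\fv^\pm,\fv^\pm]$ is central, and is zero in the real hyperbolic case. We write $(X^\pm,Z^\pm)$ for exponential coordinates on $U^\pm$, and give $X^\pm$ weight $1$ and $Z^\pm$ weight $2$. The map $u\mapsto a_{-t}ua_t$ multiplies them by $e^{\pm t}$ and $e^{\pm2t}$. The group $L$ acts irreducibly on $\fv^\pm$, and on $\fz^\pm$ when it is non-zero. By Moore's theorem \cite{Moo}, $A$ acts ergodically on $\Gamma\backslash G$.

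For $u\in U^+$ and $w\in U^-$ near the identity, there is a unique analytic decomposition
\begin{equation}\label{eqn:product}
u\,w'=w\,u'\,a_{\Delta(u,w)}\,l,\qquad u'\in U^+,\ w'\in U^-,\ l\in L,
\end{equation}
with all factors near the identity. The function $\Delta$ is the \emph{temporal distance}. It is invariant under conjugation by $A$, so each monomial in its Taylor series has the same weight in $u$ as in $w$. Its bilinear part is the $A$-component of $[\log u,\log w]$, which we write as
\[
\langle X^+,X^-\rangle+\langle Z^+,Z^-\rangle .
\]
Both pairings are non-zero multiples of the Killing form, so they are non-degenerate.

Let $\partial$ be the boundary sphere of $\tM$. The space of lifted orbits is $G/LA$, which we identify with the set $\partial^2$ of pairs $(\xi,\eta)$ of distinct forward and backward endpoints. The subspaces $\fv^\pm$ define a $G$-invariant, bracket generating distribution on $\partial$, called \emph{horizontal}.

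\begin{lem}\label{lem:forms}
The closed $G$-invariant $2$-forms on $\partial^2$ are the multiples of $d\alpha_0$, where $\alpha_0$ is the Liouville form, with two exceptions. For complex hyperbolic space, they form a space of dimension at most two. For real hyperbolic $3$-space, every other such form has non-zero integral over a fiber of $S_{g_0}\tM$.
\end{lem}

\begin{proof}
Since $G$ is semisimple, the pullback of such a form to $G$ is $d\ell$ for a unique left-invariant $1$-form $\ell$. By uniqueness, $\ell$ is $LA$-invariant, so the Killing form identifies it with an element of the center of $\mathrm{Lie}(LA)$. The summand $\mathrm{Lie}(A)$ gives the multiples of $d\alpha_0$. The algebra $\mathrm{Lie}(L)$ is $\mathfrak{so}(n-1)$, $\mathfrak u(n/2-1)$, $\mathfrak{sp}(n/4-1)\oplus\mathfrak{sp}(1)$ or $\mathfrak{spin}(7)$. Its center is a line in the two exceptional cases and is zero otherwise. When $n=3$, this line gives the multiples of the area form on the fiber $SO(3)/SO(2)$.
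\end{proof}

We will use two further results.

\begin{thm}[{\cite[Th\'eor\`eme 1.3]{BCG}}]\label{thm:bcg}
A closed Riemannian manifold whose geodesic flow is $C^1$ conjugate to that of $(M,g_0)$ is isometric to $(M,g_0)$.
\end{thm}

\begin{thm}[\cite{Jou}]\label{thm:journe}
Consider two transverse continuous foliations of complementary dimensions with uniformly smooth leaves. A function that is uniformly smooth along both of them is smooth.
\end{thm}

\subsection*{Magnetic Flows}
Let $\pi:S_gM\to M$ be the footprint map and $\alpha$ the Liouville form. The magnetic flow $\psi^t$ is Hamiltonian for
\[
\omega\coloneqq d\alpha-\pi^*\sigma,
\]
and $\alpha$ equals $1$ on its generator. The invariant volume form $\alpha\wedge\omega^{n-1}$ has total mass a dimensional constant times $\Vol(g)$. Since $n\geq3$, the Gysin sequence shows that $\pi^*$ is bijective on $H^1(M,\R)$ and injective on $H^2(M,\R)$.

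\begin{thm}[{\cite{Pat2}, \cite[Theorem C]{DP}}]\label{thm:dp}
If $\sigma$ is exact and the magnetic flow is Anosov with a $C^1$ Anosov splitting, then $\sigma=0$.
\end{thm}

Suppose that $\psi^t$ is Anosov. Then its weak bundles are transverse to the fibers of $\pi$ and it has no conjugate points \cite{Pat1}. Moreover, $\sigma$ has a primitive $\theta$ on $\tM$ with $\sup|\theta|_g<1$ \cite{BP}. The next lemma follows by a standard argument, which we recall.

\begin{lem}\label{lem:conj}
If $\MLS(g,\sigma)=\MLS(g_0,0)$, then there is a conjugacy $h:S_gM\to S_{g_0}M$ that commutes with the footprint maps up to homotopy. Each lifted weak stable leaf is the graph of a unit vector field $e_\xi$ on $\tM$, where $\xi\in\partial$ is its forward endpoint, and $de_\xi^\flat=\sigma$.
\end{lem}

\begin{proof}
By transversality, a lifted weak stable leaf covers $\tM$, so it is the graph of a unit field $e$. The form $\omega$ vanishes on it, so $de^\flat=\sigma$. The closed form $e^\flat-\theta$ calibrates the orbits for the Finsler metric $|v|_g-\theta(v)$. Hence the orbits are minimizing, and they are uniform quasi-geodesics for $g_0$.

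Fix $x\in\tM$. The map $(v,t)\mapsto\pi\psi^tv$, for $v\in S_x\tM$ and $t>0$, gives polar coordinates about $x$. By transversality and hyperbolicity, the differential of the angular coordinate tends to zero at infinity. So distinct rays from $x$ have distinct endpoints, and weak stable leaves correspond bijectively to points of $\partial$. Two orbits with the same pair of endpoints therefore stay a bounded distance apart inside one weak stable leaf for all time, and so they coincide.

Send $v$ to the unit vector nearest to $\pi(v)$ on the oriented $g_0$-geodesic with the same endpoints. This equivariant H\"older map $H$ satisfies $H\psi^tv=\psi_0^{c(v,t)}Hv$ for a cocycle $c$, and $c(v,t)-t$ vanishes on periodic orbits. By the Livshits theorem, we can slide $H$ along the orbits to make it preserve time. The resulting map is injective, so it is a homeomorphism by invariance of domain. Its lift moves footprints a bounded distance.
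\end{proof}

\subsection*{The K\"ahler Family}
Let $\tM$ be the unit ball of $\C^{n/2}$, with complex structure $J$ and $\Omega=g_0(J\cdot,\cdot)$. For $\xi\in\partial$, put $\ell_\xi(z)\coloneqq\log(1-z\cdot\bar\xi)$. The Busemann function is $B_\xi=\re\ell_\xi-\frac12\log(1-|z|^2)$. Its $g_0$-gradient $\nu_\xi$ satisfies
\begin{equation}\label{eqn:hess}
\nabla\nu_\xi=I-\nu_\xi\otimes\nu_\xi+J\nu_\xi\otimes J\nu_\xi .
\end{equation}
It follows that $d\,g_0(J\nu_\xi,\cdot)=2\Omega$. Up to forms that do not depend on $\xi$, the $g_0$-duals of $\nu_\xi$ and $J\nu_\xi$ are $\re d\ell_\xi$ and $\im d\ell_\xi$. Set
\[
\zeta\coloneqq e^{i\phi}\cos\phi,\qquad e'_\xi\coloneqq-\frac{e^{-\phi J}\nu_\xi}{\cos\phi},\qquad b'_\xi\coloneqq-\re(\zeta\ell_\xi).
\]
Then $e'_\xi$ is a $g_\phi$-unit field, and
\begin{equation}\label{eqn:modelb}
g_\phi(e'_\xi,\cdot)=db'_\xi+\theta',\qquad d\theta'=\sigma_\phi,
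\end{equation}
with $\theta'$ independent of $\xi$. So the integral curves of $e'_\xi$ are magnetic geodesics of $(g_\phi,\sigma_\phi)$, and $B_\xi$ decreases along them at unit speed. Each one is equidistant from a geodesic inside a complex line. Projecting onto that geodesic gives a smooth $G$-equivariant conjugacy with $\psi_0^t$ \cite{Ada}. We use it to regard the forms $\alpha_\phi$ and $\omega_\phi$ of $(g_\phi,\sigma_\phi)$ as forms on $S_{g_0}M$.

In the coordinates $(z,\xi)$, Equation \eqref{eqn:modelb} gives $\omega_\phi=-d(d_\xi b')$. Differentiating $|db'_\xi+\theta'|=1$ in $\xi$ shows that $d_\xi b'$ is constant along orbits. Letting $z$ tend to the backward endpoint $\eta$, we obtain
\begin{equation}\label{eqn:Xi}
\omega_\phi=\re(\zeta\,\Xi),\qquad\text{where }\ \Xi\coloneqq d\big(d_\xi\ell_\xi(\eta)\big).
\end{equation}

\section{Outline of the Proofs}\label{sec:outline}

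We begin in the setting of Theorem \ref{thm:smooth}, and write $W^+$ and $W^-$ for the strong unstable and stable foliations of $\psi^t$. If $\hat z\in\Gamma\backslash G$ lies over $h(z)$, then the equation
\[
h(z')=\hat z\,\kappa^\pm_{\hat z}(z')\,L
\]
defines homeomorphisms $\kappa^\pm_{\hat z}:W^\pm(z)\to U^\pm$. Call a polynomial $P$ on $U^\pm$ \emph{regular} if the functions $P\circ\kappa^\pm_{\hat z}$ are smooth on the local leaves, with bounds independent of $\hat z$. Part (i) of Theorem \ref{thm:smooth} says that $X^\pm$ and $Z^\pm$ are regular for one choice of sign. The first lemma reduces this to a statement about a single leaf.

\begin{lem}\label{lem:spread}
Fix a sign. Let $P$ be a non-constant polynomial on $U^\pm$ such that $P\circ\kappa^\pm_{\hat z}$ is smooth near $z$ for one $\hat z$. Then $X^\pm$ is regular. If $P$ is the sum of a non-zero linear form in $Z^\pm$ and a polynomial in $X^\pm$, then $Z^\pm$ is regular as well.
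\end{lem}

Such a polynomial is supplied by any periodic orbit. We will see that the leading term of the temporal distance there is a sum of products, each with one smooth factor. Comparing with the formula for $\Delta$ gives the following.

\begin{lem}\label{lem:oneside}
For at least one sign, both $X^\pm$ and $Z^\pm$ are regular.
\end{lem}

The Hamiltonian assumption enters only in the next step.

\begin{lem}\label{lem:otherside}
If $\psi^t$ is Hamiltonian and $h$ is uniformly smooth along $W^+$, then $h$ is a smooth diffeomorphism and the lift of $h_*\omega$ is $G$-invariant.
\end{lem}

Since we may reverse time, Lemmas \ref{lem:oneside} and \ref{lem:otherside} prove Theorem \ref{thm:smooth}. Its conclusions are unaffected by passing to a finite cover.

Now let $(g,\sigma)$ be an Anosov magnetic system with $\MLS(g,\sigma)=\MLS(g_0,0)$. The conjugacy $h$ of Lemma \ref{lem:conj} is smooth, and $h_*\omega$ defines a closed $G$-invariant form on $\partial^2$. Suppose that $g_0$ is not complex hyperbolic. Since $\omega$ vanishes on the fibers of $\pi$, Lemma \ref{lem:forms} shows that $h_*\omega$ is a multiple of $d\alpha_0$. Hence $\pi^*\sigma$ is exact, and so is $\sigma$. In the complex hyperbolic case we have the following instead.

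\begin{lem}\label{lem:volume}
If $g_0$ is complex hyperbolic, then there is a $\phi\in(-\pi/2,\pi/2)$ with $h_*\omega=\omega_\phi$, $[\sigma]=[\sigma_\phi]$ and $\Vol(g)=\Vol(g_\phi)$.
\end{lem}

As $\Vol(g_\phi)=\cos^n\phi\,\Vol(g_0)$, the form $\sigma$ is exact under the hypotheses of Theorem \ref{thm:main}. Exactness descends from a finite cover, so we may now work on $M$ itself. The Anosov splitting of $\psi^t$ is smooth because $h$ is, and Theorem \ref{thm:dp} gives $\sigma=0$. By Theorem \ref{thm:bcg}, there is an isometry from $g$ to $g_0$. By Mostow rigidity, we can compose it with an isometry of $g_0$ to make it homotopic to the identity. This proves Theorem \ref{thm:main}.

In the setting of Theorem \ref{thm:kahler} we have $\phi\neq0$, and $\phi$ is determined by $\Vol(g)$ and $[\sigma]$. On the cover corresponding to $\Gamma\cap G$, the class $[\sigma]=\sin2\phi\,[\Omega]$ is invariant under deck transformations. So no element of $\Gamma$ is antiholomorphic, which means that $\Gamma\subset G$ and that $\Omega$ descends to $M$. The last lemma finishes the proof.

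\begin{lem}\label{lem:bary}
If $\cos2\phi\geq2/n$ in Lemma \ref{lem:volume}, then there is a diffeomorphism $f$ homotopic to the identity with $f^*g_\phi=g$ and $f^*\sigma_\phi=\sigma$.
\end{lem}

\section{Proof of Theorem \ref{thm:smooth}}\label{sec:smooth}

We start by spreading smoothness from one leaf, using an inequality of Lasota--Yorke type.

\begin{proof}[Proof of Lemma \ref{lem:spread}]
We treat the sign $+$ and drop it from the notation. Suppose first that $\hat z$ has a dense forward $A$-orbit. Let $Q$ be a polynomial with $Q\circ\kappa_{\hat z}$ smooth near $z$, and let $Q_m$ be its homogeneous part of lowest weight $m$. We claim that $Q_m$ is regular.

On the ball of a fixed small radius about $\psi^tz$ in its unstable leaf, define
\[
q_t\coloneqq e^{mt}\,Q\circ\kappa_{\hat z}\circ\psi^{-t}=Q_m\circ\kappa_{\hat za_t}+O(e^{-t}).
\]
These functions are smooth for large $t$. They are uniformly bounded, because $h$ is uniformly continuous along leaves. We have $q_{t+S}=e^{mS}q_t\circ\psi^{-S}$. If $\lambda>0$ is a contraction rate of $\psi^{-t}$ along $W^+$, then the chain rule gives
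\[
\|q_{t+S}\|_{C^k}\leq C_k\,e^{(m-k\lambda)S}\|q_t\|_{C^k}+C_{k,S}\|q_t\|_{C^{k-1}},
\]
with $C_k$ independent of $S$. Take any $k>m/\lambda$, and then take $S$ large. Interpolating the $C^{k-1}$ norm between the $C^k$ and $C^0$ norms, we get
\[
\|q_{t+S}\|_{C^k}\leq\tfrac12\|q_t\|_{C^k}+C .
\]
Thus $\|q_t\|_{C^k}$ stays bounded as $t\to\infty$. Every point of $\Gamma\backslash G$ is a limit of points $\hat za_{t_j}$ with $t_j\to\infty$, and local leaves vary continuously in the $C^\infty$ topology. The claim follows from the Arzel\`a--Ascoli theorem.

Now let $\hat z$ be arbitrary. The set of points with dense forward orbit has full measure and is invariant under $U^-LA$. So it contains $\hat zu$ for a dense set of $u\in U^+$. For small such $u$, the claim applies at $\hat zu$ to $Q=P(u\,\cdot)-P(u)$. Since $\fv$ generates the Lie algebra and $P$ is not constant, we can choose $u$ so that $Q$ has a non-zero part of weight $1$. Hence some non-zero linear form in $X$ is regular. The regular linear forms make up an $L$-invariant subspace, so $X$ is regular by irreducibility.

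In the second case, we may now subtract the polynomial in $X$ and assume that $P$ is a linear form in $Z$. Then $P(u\,\cdot)-P$ is an affine function of $X$, so $P\circ\kappa_{\hat zu}$ is smooth near its base point. The claim shows that $P$ is regular, and irreducibility shows that $Z$ is regular.
\end{proof}

Next we set up coordinates near a periodic point $p$ of period $T$. Take a transversal through $p$, with return map $F$ and return time $T+\tau$. Choose coordinates $(x,y)$ in which the generalized eigenspaces of $DF(p)$, grouped by modulus, are coordinate subspaces, with $x$ unstable and $y$ stable. A coordinate belonging to the modulus $e^{\pm\lambda T}$ is given the \emph{weight} $\lambda>0$. Let $E$ multiply each coordinate of weight $\lambda$ by $e^{-\lambda T}$, and put
\[
D^t(x,y)\coloneqq(E^{-t}x,E^ty).
\]
We can choose the transversal and the coordinates so that
\begin{equation}\label{eqn:normal}
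F\circ D^t=D^t\circ F\qquad\text{and}\qquad\tau\circ D^t=\tau .
\end{equation}
Indeed, the Poincar\'e--Dulac procedure achieves this for Taylor series, since changing the transversal adds a coboundary to $\tau$. The $D$-invariant monomials form a finitely generated monoid, over which the equivariant monomial vector fields are finitely generated. Borel's lemma, applied in the generators, therefore realizes these series by a smooth map and a smooth function satisfying \eqref{eqn:normal}. The flat error in $F$ is removed by the Sternberg--Chen theorem \cite[\S6.6]{KH}. The flat error in $\tau$ is a smooth coboundary near $p$: split it into parts flat along the two axes, cut them off, and sum one along forward orbits and the other along backward orbits.

By \eqref{eqn:normal}, the axes are invariant and $\tau$ vanishes on them, so they are the local leaves of $W^\pm(p)$. We write $x$ and $y$ for points of these axes. Let $\mathcal S_x$ and $\mathcal U_y$ be the intersections of the transversal with the local weak stable leaf of $x$ and the local weak unstable leaf of $y$. They are smooth graphs over the stable and unstable axes, and we use these projections as coordinates on them.

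Put $\Phi\coloneqq D^{-1}F$, let $\Phi_+$ and $\Phi_-$ be its restrictions to the unstable and stable axes, and let $\Phi_0\coloneqq\Phi_+\times\Phi_-$. The maps $\Phi_\pm$ commute with $E^t$, so they are weighted homogeneous polynomial maps. They act on the polynomials of each weight with eigenvalues of modulus one. In particular, the coefficients of $\Phi_0^j$ grow at most polynomially in $|j|$.

\begin{lem}\label{lem:orbit}
There is a $c>0$ with the following property. For small $x,y$ and large $k$, there is an $F$-orbit $z_0,\dots,z_k$ near $p$ with $z_0\in\mathcal U_y$ and $z_k\in\mathcal S_x$, and
\[
z_j=(E^{k-j}\hat x_j,E^j\hat y_j),\qquad(\hat x_j,\hat y_j)=(\Phi_+^{j-k}x,\Phi_-^jy)+O(e^{-ck}).
\]
\end{lem}

\begin{proof}
By \eqref{eqn:normal}, the points $z_j$ form an $F$-orbit exactly when the points $(\hat x_j,\hat y_j)$ form an orbit of $E^{-k/2}\Phi E^{k/2}$. Each monomial in a component of $\Phi-\Phi_0$ has total weight strictly greater than the weight of that component. So the rescaled map is exponentially close to $\Phi_0$ on any ball of radius polynomial in $k$.

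Start its orbit at $(\Phi_+^{-k}x',y')$, with $(x',y')$ near $(x,y)$. By induction on $j\leq k$, the point $\Phi_0^{-j}(\hat x_j,\hat y_j)$ moves by an exponentially small amount at each step. This gives the estimate with $(x',y')$ in place of $(x,y)$, and shows that the orbit stays near $p$. The two boundary conditions take the form $(x',y')=(x,y)+O(e^{-ck})$, with an error continuous in $(x',y')$. Brouwer's theorem provides a solution.
\end{proof}

Call $(s,t,\tau)$ \emph{admissible} if $s_x$ is a smooth function on $\mathcal S_x$ vanishing at $x$ for each $x$, if $t_y$ is a smooth function on $\mathcal U_y$ vanishing at $y$ for each $y$, and if $\tau$ is any smooth $D$-invariant function vanishing at $p$. No regularity in the parameters $x,y$ is required. Define
\[
\Delta_k(x,y)\coloneqq s_x(z_k)-t_y(z_0)+\sum_{j=0}^{k-1}\tau(z_j).
\]

\begin{lem}\label{lem:leading}
Let $(s,t,\tau)$ be admissible and let $m>0$. Suppose that $e^{mkT}\Delta_k(x,y)$ is bounded in $k$ for all small $x,y$, and that it converges pointwise to $K(x,y)$ along a subsequence. Let $\mu^+$ and $\mu^-$ be finitely supported signed measures on the two axes, near $p$, that annihilate all polynomials of weight $m$. Then $(\mu^+\otimes\mu^-)(K)=0$.
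\end{lem}

\begin{proof}
Say that the triple has order $r$ if the Taylor series of the functions $s_x$ and $t_y$ have no monomials of weight less than $r$, and that of $\tau$ has none of weight less than $r$ in $x$. The possible weights form a discrete set, and the triple has order equal to the smallest positive one.

Suppose that it has order $r$, and let $\bar s_x$, $\bar t_y$ and $\bar\tau$ be the parts of weight $r$. Note that $\tau(z_j)=\tau(E^{k/2}\hat x_j,E^{k/2}\hat y_j)$. Lemma \ref{lem:orbit} gives $e^{rkT}\Delta_k=K_k+o(1)$, where
\[
K_k(x,y)\coloneqq\bar s_x(\Phi_-^ky)-\bar t_y(\Phi_+^{-k}x)+\sum_{j=0}^{k-1}\bar\tau(\Phi_+^{j-k}x,\Phi_-^jy).
\]
If $r>m$, then $K=0$. If $r=m$, then $\mu^+\otimes\mu^-$ annihilates every $K_k$, and hence $K$. So it suffices to show that, when $r<m$, we can raise the order without changing $\Delta_k$.

For fixed $x$ and $y$, the sequence $(K_k)_{k\geq0}$ is a finite sum of terms $c\,k^d\beta^k$ with $|\beta|=1$. If $r<m$, it tends to zero, so it vanishes for all $k\geq0$. The equation $K_0=0$ says that
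\[
\rho(x,y)\coloneqq\bar s_x(y)=\bar t_y(x)
\]
is a polynomial of weight $r$ in each variable. In particular, $\rho$ is $D$-invariant. The equation $K_1=0$ says that $\bar\tau=\rho-\rho\circ\Phi_0$. Replace the triple by
\[
\big(s_x-\rho|_{\mathcal S_x},\ \ t_y-\rho|_{\mathcal U_y},\ \ \tau+\rho\circ F-\rho\big).
\]
This triple is admissible, and it gives the same $\Delta_k$ because the sum telescopes. The lowest weight parts of $\rho|_{\mathcal S_x}$, $\rho|_{\mathcal U_y}$ and $\rho\circ F=\rho\circ\Phi$ are $\rho(x,\cdot)$, $\rho(\cdot,y)$ and $\rho\circ\Phi_0$. So the new triple has higher order.
\end{proof}

We apply this lemma twice, with $m=1$ and then with $m=2$.

\begin{proof}[Proof of Lemma \ref{lem:oneside}]
Let $\hat p$ lie over $h(p)$, so that $\hat pa_T=\hat pl_0$ for some $l_0\in L$. We regard $X^+,Z^+$ as continuous functions of $x$, and $X^-,Z^-$ as continuous functions of $y$, through the charts $\kappa^\pm_{\hat p}$. Put $w\coloneqq\kappa^-_{\hat p}(y)$ and
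\[
u_k\coloneqq\kappa^+_{\hat p}(\psi^{-kT}x)=l_0^{-k}a_{kT}\,\kappa^+_{\hat p}(x)\,a_{-kT}l_0^k .
\]
Fix a subsequence along which $l_0^k\to1$.

Let $T+\tau$ be the return time. Define $s_x$ and $t_y$ by requiring $\psi^{s_x(z)}z$ to lie in the local leaf $W^-(x)$, and $\psi^{t_y(z)}z$ to lie in the local leaf $W^+(y)$. Then $\Delta_k(x,y)$ is the time taken by the orbit of $z_0$ to pass from $W^+(y)$ to $W^-(\psi^{-kT}x)$. The conjugacy preserves time and strong leaves, so \eqref{eqn:product} gives
\[
\Delta_k(x,y)=\Delta(u_k,w).
\]
Thus Lemma \ref{lem:leading} applies with $m=1$ and $K=\langle X^+,X^-\rangle$, and we obtain
\[
\langle\mu^+(X^+),\mu^-(X^-)\rangle=0 .
\]
If no non-zero linear form in $X^+$ is a polynomial in $x$, then $\mu^+(X^+)$ takes every value in $\fv^+$. In that case $\mu^-(X^-)=0$ for all $\mu^-$, so $X^-$ is a polynomial in $y$. By Lemma \ref{lem:spread}, either $X^+$ or $X^-$ is regular. After reversing time if necessary, we assume that $X^+$ is regular. If $\fz^\pm=0$, we are done.

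Otherwise, for $z\in\mathcal U_y$ put
\[
t'_y(z)\coloneqq t_y(z)+\big\langle X^+\big(\kappa^+_{\hat pw}(\psi^{t_y(z)}z)\big),\,X^-(w)\big\rangle .
\]
This is smooth in $z$ because $X^+$ is regular, so $(s,t',\tau)$ is admissible. The associated sequence is $\Delta'(u_k,w)$, where
\[
\Delta'(u,w)\coloneqq\Delta(u,w)-\langle X^+(u'),X^-(w)\rangle
\]
and $u'$ is as in \eqref{eqn:product}. The function $\Delta'$ is analytic and invariant under conjugation by $A$. Its part of weight $1$ cancels, since $u'=u$ when $w=1$. Its part of weight $2$ has the form
\[
K'=\langle Z^+,Z^-+q(X^-)\rangle+q'(X^+;w),
\]
where $q$ is quadratic and $q'$ is quadratic in $X^+$.

Apply Lemma \ref{lem:leading} with $m=2$, using only those $\mu^+$ that also annihilate the quadratic forms in $X^+$. We obtain
\[
\big\langle\mu^+(Z^+),\,\mu^-(Z^-+q(X^-))\big\rangle=0 .
\]
As before, there are two cases. Either a non-zero linear form in $Z^+$ differs from a polynomial in $x$ by a quadratic form in $X^+$, or $Z^-+q(X^-)$ is a polynomial in $y$. By Lemma \ref{lem:spread}, $X^+$ and $Z^+$ are regular in the first case, and $X^-$ and $Z^-$ are regular in the second.
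\end{proof}

It remains to pass from one foliation to the other.

\begin{proof}[Proof of Lemma \ref{lem:otherside}]
We first show that $Dh$ is invertible along $W^+$. The unstable Jacobian $\Jac h$ is continuous, and by Sard's theorem it is not identically zero. Choose $z$ with a dense forward orbit and $\Jac h(z)\neq0$. By bounded distortion, the image under $\psi^{-t}$ of the local unstable leaf of $\psi^tz$ has volume comparable to $1/\Jac\psi^t(z)$. The image of this set under $h$ has volume comparable to $1/\Jac\psi_0^t$. These two quantities are therefore comparable for $t\geq0$, and so $\Jac h(\psi^tz)$ is bounded away from zero. By density, $\Jac h$ never vanishes.

It follows that $\|D\psi^{-t}|_{TW^+}\|\leq Ce^{-t}$ for $t\geq0$. The invariant form $\omega$ vanishes on $TW^+$ and on $TW^-$, and pairs them non-degenerately. Hence
\begin{equation}\label{eqn:rates}
\|D\psi^{\mp t}|_{TW^\pm}\|\leq Ce^{-t}\qquad\text{for all }t\geq0 .
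\end{equation}

The orbit space $\mathcal O$ of the lifted flow is a smooth manifold with symplectic form $\omega$, and $h$ induces a homeomorphism $(\xi,\eta):\mathcal O\to\partial^2$. The level sets of $\xi$ and $\eta$ are smooth and Lagrangian. Let $R(\xi,\xi';\eta,\eta')$ be the integral of a local primitive of $\omega$ around a small loop in $\mathcal O$ that joins the four points of $\{\xi,\xi'\}\times\{\eta,\eta'\}$ along level sets. It does not depend on the primitive or on the paths. It is continuous, $\Gamma$-invariant and additive in each pair of variables. Thus, locally, it is the mixed second difference of the continuous function
\[
S(\xi,\eta)\coloneqq R(\xi_0,\xi;\eta_0,\eta).
\]
The distributions $d_\xi d_\eta S$, taken in the smooth structure of $\partial^2$, patch together to a $\Gamma$-invariant current $\Theta$ on $\partial^2$.

Let $V(\xi)$ and $V'(\eta)$ be smooth horizontal vector fields. Let $\xi'$ and $\eta'$ be the images of $\xi$ and $\eta$ under their time $\epsilon$ maps. Each side of the resulting rectangle is represented by two points of a strong leaf of $\psi_0^t$ that stay a bounded distance apart for time $\log(1/\epsilon)$ in the expanding direction. The same is then true for $\psi^t$. By \eqref{eqn:rates}, each side has length $O(\epsilon)$ in $\mathcal O$, and so $R=O(\epsilon^2)$ locally uniformly. Letting $\epsilon\to0$, we find that $VV'S$ is locally bounded.

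The restriction of $\Theta$ to pairs of horizontal vectors is therefore given by a bounded measurable function $\Gamma\backslash G\to(\fv^+\otimes\fv^-)^*$. This function is $A$-invariant, because $A$ acts trivially on $\fv^+\otimes\fv^-$. By ergodicity it is constant. So for $\gamma\in G$, the current $\gamma^*\Theta-\Theta$ is locally $d_\xi d_\eta S'$, where $VV'S'=0$ for all horizontal $V$ and $V'$. Taking brackets in each variable gives $d_\xi d_\eta S'=0$. Hence $\Theta$ is $G$-invariant. Since $G$ is transitive on $\partial^2$, the current $\Theta$ is smooth, and so $S$ is a smooth function on $\partial^2$ near $(\xi_0,\eta_0)$.

The map $\xi:\mathcal O\to\partial$ is constant on stable leaves, and is a uniformly smooth local diffeomorphism on unstable leaves. By Theorem \ref{thm:journe}, it is a smooth submersion. Its fibers are Lagrangian, so it extends locally to smooth coordinates $(\xi,\mathsf p)$ on $\mathcal O$ with $\omega=d(\mathsf p\cdot d\xi)$. Computing $S$ with this primitive gives
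\[
\mathsf p(\xi,\eta)=\mathsf p(\xi,\eta_0)\pm\partial_\xi S(\xi,\eta),
\]
where the sign depends only on the orientation of the loop. The first term on the right is smooth, because it describes a single unstable leaf. Thus the homeomorphism $\partial^2\to\mathcal O$ is smooth, and it pulls $\omega$ back to $\pm\Theta$. By Sard's theorem, $\Theta$ is non-degenerate somewhere. By $G$-invariance it is non-degenerate everywhere, so this homeomorphism is a diffeomorphism.

For both flows, strong stable leaves embed smoothly in the orbit space. Hence $h$ is uniformly smooth along $W^-$. It is also uniformly smooth along weak unstable leaves, so it is smooth by Theorem \ref{thm:journe}. Its differential is invertible along the flow and on the orbit space, which completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:kahler}}\label{sec:kahler}

Only Lemmas \ref{lem:volume} and \ref{lem:bary} remain, so we assume that $g_0$ is complex hyperbolic. We use the smooth conjugacies to identify the unit tangent bundles of $g$, $g_0$ and $g_\phi$ with one manifold $N$. It carries homotopic projections $\pi,\pi':N\to M$, coming from $g$ and $g_\phi$. The first proof is a higher-dimensional form of the helicity computation for surfaces in \cite{Pat3}.

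\begin{proof}[Proof of Lemma \ref{lem:volume}]
The form $\omega_\phi$ is exact on $N$ only for $\phi=0$. By Lemma \ref{lem:forms} and Equation \eqref{eqn:Xi}, the forms $\re\Xi$ and $\im\Xi$ are thus a basis of the closed $G$-invariant $2$-forms. We have
\[
\int_N\alpha\wedge\omega_\phi^{n-1}=\int_N\alpha_\phi\wedge\omega_\phi^{n-1}=O(\cos^n\phi).
\]
Dividing by $\cos^{n-1}\phi$ and letting $\phi\to\pi/2$ gives $\int_N\alpha\wedge(\im\Xi)^{n-1}=0$. So $\omega$ is not a multiple of $\im\Xi$, and therefore $\omega=r\omega_\phi$ for some real $r\neq0$ and some $|\phi|<\pi/2$. It follows that $[\sigma]=r[\sigma_\phi]$. Since $\alpha$ and $\alpha_\phi$ both equal $1$ on the generator,
\begin{equation}\label{eqn:vol}
\alpha\wedge\omega^{n-1}=r^{n-1}\,\alpha_\phi\wedge\omega_\phi^{n-1}.
\end{equation}

Let $\Pi:N\times[0,1]\to M$ be a smooth homotopy from $\pi$ to $\pi'$. Choose a primitive $\beta$ of $\omega+\Pi^*\sigma$ that restricts to $\alpha$ on $N\times\{0\}$. Its restriction to $N\times\{1\}$ differs from $r\alpha_\phi$ by the sum of an exact form and the $\pi'$-pullback of a $1$-form on $M$. Put
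\[
Q\coloneqq\sum_{j=0}^{n-1}\omega^j\wedge(-\Pi^*\sigma)^{n-1-j}.
\]
Then $d(\beta\wedge Q)=\omega^n-(-\Pi^*\sigma)^n=0$, so $\beta\wedge Q$ has the same integral over the two ends.

Each end bounds a unit disc bundle, over which we extend $\omega$ as $d\alpha-\pi^*\sigma$ or as $r(d\alpha_\phi-\pi'^*\sigma_\phi)$. By Stokes' theorem, the integral of $\beta\wedge Q$ is the integral of $\omega^n$ over that disc bundle. The magnetic term does not contribute to this top power, so
\[
\int_N\alpha\wedge\omega^{n-1}=r^n\int_N\alpha_\phi\wedge\omega_\phi^{n-1}.
\]
Comparing with \eqref{eqn:vol}, we get $r=1$ and $\Vol(g)=\Vol(g_\phi)$.
\end{proof}

The barycenter argument rests on a determinant inequality.

\begin{lem}\label{lem:det}
Let $H$ be a positive definite symmetric operator on $\R^n=\C^{n/2}$ with $\tr H=1$, and suppose that $|\phi|<\pi/2$ and $\cos2\phi\geq2/n$. Then
\[
\det\big(I-H-JHJ+nHe^{2\phi J}\big)\geq(2\cos\phi)^n\sqrt{\det(nH)},
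\]
with equality only if $H=I/n$.
\end{lem}

\begin{proof}
Write $[S]\coloneqq(\det S)^{1/n}$. By Minkowski's inequality, this is superadditive on positive semidefinite symmetric operators. If $S$ is positive definite, then the skew operator $S^{-1/2}JS^{-1/2}$ has eigenvalues $\pm i/s_j$ with $\prod s_j^2=\det S$. For real $q$, this gives
\[
[S+qJ]^2=\prod_{j=1}^{n/2}(s_j^2+q^2)^{2/n}\geq[S]^2+q^2 .
\]
Put $d\coloneqq[nH]$, $c\coloneqq\cos2\phi-2/n\geq0$, $q\coloneqq\sin2\phi$ and $P\coloneqq I+H-JHJ$. The operator $P$ is positive definite, commutes with $J$, and satisfies $[P]\geq1+2d/n$. The operator in the statement is
\[
\mathcal M\coloneqq P+nH(c+qJ)=nHP^{-1/2}\big(P^{1/2}(nH)^{-1}P^{1/2}+c+qJ\big)P^{1/2}.
\]
Its determinant is therefore positive, and
\begin{align*}
[\mathcal M]^2&\geq([P]+cd)^2+q^2d^2\\
&\geq(1+d\cos2\phi)^2+d^2\sin^22\phi=(1-d)^2+4d\cos^2\phi .
\end{align*}
Equality in the lemma forces $d=1$, and then $H=I/n$ because $\tr H=1$.
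\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bary}]
The lift $\widetilde N$ of $N$ over $\tM$ is simply connected, and $\omega=\omega_\phi$. So there is a function $\chi$ on $\widetilde N$ with
\[
d\chi=(\alpha-\pi^*\theta)-(\alpha_\phi-\pi'^*\theta').
\]
For $x,z\in\tM$ and $\xi\in\partial$, let $v=e_\xi(x)$ and put
\[
b(x,z,\xi)\coloneqq\chi(v)+b'_\xi(\pi'v)-b'_\xi(z).
\]
Equation \eqref{eqn:modelb} gives $d_xb=e_\xi^\flat-\theta$.

For $\gamma\in\Gamma$, write $\gamma^*\theta-\theta=dk$ and $\gamma^*\theta'-\theta'=dk'$. When $\gamma$ is applied to $(x,z,\xi)$, the term $\chi(v)$ changes by $k'(\pi'v)-k(x)$ plus a constant. The other two terms together change by $k'(z)-k'(\pi'v)$. So $b$ changes by a quantity independent of $\xi$. The visual measures $e^{-nB_\xi(z)}d\xi$ are equivariant, where $d\xi$ is the round measure. Hence so are the probability measures $\mu_{x,z}$ proportional to
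\[
\exp\big(2n\,b(x,z,\xi)-nB_\xi(z)\big)\,d\xi .
\]
Since $2\zeta-1=e^{2i\phi}$, this density depends on $z$, up to normalization, only through the factor
\begin{equation}\label{eqn:density}
\exp\big(n\re(e^{2i\phi}\ell_\xi(z))\big).
\end{equation}

Define
\[
\mathcal V(x,z)\coloneqq\int_\partial\nu_\xi(z)\,d\mu_{x,z}(\xi)\in T_z\tM .
\]
At a zero of $\mathcal V$, terms in the logarithmic derivative of the density that do not depend on $\xi$ make no contribution to the derivative of $\mathcal V$. Put
\[
H\coloneqq\int\nu_\xi\otimes\nu_\xi\,d\mu_{x,z},\quad H'\coloneqq\int e_\xi\otimes e_\xi^\flat\,d\mu_{x,z},\quad\Lambda\coloneqq n\int\nu_\xi\otimes e_\xi^\flat\,d\mu_{x,z}.
\]
The operators $H$ and $H'$ are positive definite with trace $1$, for $g_0$ and $g$ respectively. From \eqref{eqn:hess} and \eqref{eqn:density}, at a zero of $\mathcal V$ we have
\[
\nabla_z\mathcal V=I-H-JHJ+nHe^{2\phi J},\qquad d_x\mathcal V=2\Lambda .
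\]

By Lemma \ref{lem:det}, every zero of $\mathcal V(x,\cdot)$ is non-degenerate and has index $+1$. The factor \eqref{eqn:density} is comparable to $|1-z\cdot\bar\xi|^{n\cos2\phi}$, and $\cos2\phi>0$. So for fixed $x$, the measures $\mu_{x,z}$ have uniformly bounded densities with respect to $d\xi$. When $z$ is far from the origin, $\nu_\xi(z)$ is close to the outward radial vector for all $\xi$ outside a set of small measure. Thus $\mathcal V(x,\cdot)$ points outward on large spheres. By the Poincar\'e--Hopf theorem it has exactly one zero $f(x)$. The map $f$ is smooth and equivariant, so it descends to a map $M\to M$ homotopic to the identity.

The Cauchy--Schwarz inequality gives
\[
|\det\Lambda|\leq\sqrt{\det(nH)\det(nH')}\leq\sqrt{\det(nH)} .
\]
Together with Lemma \ref{lem:det}, this shows that $df=-2(\nabla_z\mathcal V)^{-1}\Lambda$ has Jacobian at most $\cos^{-n}\phi$ from $g$ to $g_0$. In other words, its Jacobian from $g$ to $g_\phi$ is at most $1$. Since $f$ has degree one and $\Vol(g)=\Vol(g_\phi)$, equality holds everywhere.

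Consequently $H=I/n$ and $H'=I/n$. Then $\Lambda$ has norm at most $1$ and $|\det\Lambda|=1$, so it is an isometry from $g$ to $g_0$. Moreover,
\[
\int g_0(\Lambda e_\xi,\nu_\xi)\,d\mu_{x,f(x)}=\frac1n\tr(\Lambda^*\Lambda)=1,
\]
so $\Lambda e_\xi=\nu_\xi$ for every $\xi$. We also have $\nabla_z\mathcal V=I+e^{2\phi J}=2\cos\phi\,e^{\phi J}$. Therefore
\[
df=-\frac{e^{-\phi J}\Lambda}{\cos\phi},\qquad f^*g_\phi=g,\qquad df(e_\xi)=e'_\xi .
\]
A local isometry of degree one between closed manifolds is a diffeomorphism. Finally, $f$ pulls $g_\phi(e'_\xi,\cdot)$ back to $e_\xi^\flat$, and taking exterior derivatives gives $f^*\sigma_\phi=\sigma$.
\end{proof}

\end{document}
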